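\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fb}{\mathfrak b}
\newcommand{\LL}{\mathbb L}

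\title{The $\ell$-modular local theta correspondence at non-banal primes: Howe duality at first occurrence, small rank and reduction modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a $p$-adic field and $R$ an algebraically closed field of characteristic $\ell\neq p$. For orthogonal--symplectic dual pairs, Howe duality over $R$ is known under banality assumptions on $\ell$ and is false in general. We show that, for every $\ell\neq p$, each failure involves a representation of the larger group that is \emph{old}: up to a twist, it is already a subquotient of the Weil representation of a smaller pair. On the other representations Howe duality holds, with multiplicity one. We also prove, for all $p$ and all $\ell\neq p$, that $\Theta$-lifts have finite length and commute with reduction modulo $\ell$ up to old terms. In the stable range we obtain a correspondence defined on all irreducible representations. It preserves decomposition numbers and classifies the smooth representations of small rank.
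\end{abstract}

\section*{Introduction}

The $\ell$-modular theta correspondence was set up in \cite{Tri20} with congruences between automorphic forms in view. The primes that carry most congruences are the non-banal ones, which divide the pro-orders of the groups involved. At these primes cuspidal representations need not be projective, the inductive proofs of Howe duality break down, and the statement itself can fail. This paper gives a form of the correspondence that is valid at every prime $\ell\neq p$ and describes how it interacts with congruences.

\subsection*{The modular correspondence}

Let $F$ be a finite extension of $\mathbb Q_p$, with $p=2$ allowed, and let $R$ be an algebraically closed field of characteristic $\ell\neq p$. Let $V$ and $V'$ be two spaces over $F$, one symplectic and one orthogonal. Let $G$ and $H$ be their isometry groups, the symplectic one being replaced by its metaplectic cover. The Weil representation $\omega=\omega_{V,V'}$ is a representation of $G\times H$ over $R$. For an irreducible representation $\pi$ of either group, the largest $\pi$-isotypic quotient of $\omega$ has the form $\pi\otimes\Theta(\pi)$. Following \cite{Tri20}, Howe duality consists of three assertions:
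\begin{enumerate}
\item[($\Theta_1$)] $\Theta(\pi)$ has finite length;
\item[($\Theta_2$)] its cosocle $\theta(\pi)$ is irreducible or zero;
\item[($\Theta_3$)] $\theta$ is injective where it is non-zero.
\end{enumerate}

\paragraph{Earlier work.} Over $\mathbb C$ these assertions were established through the work of Howe, Rallis, Kudla, Waldspurger, Gan and Takeda; see \cite{Ral84,Kud86,MVW87,Wal90,GT16}. In positive characteristic, M\'inguez \cite{Min06} treated pairs of type II for banal $\ell$. For pairs of type I, Trias \cite{Tri25} proved Howe duality for all but finitely many $\ell$, and Droschl \cite{Dro26b} proved it for strongly banal $\ell$. Compatibility with reduction modulo $\ell$ was obtained in \cite{Tri20,Tri26} for cuspidal representations, under banality assumptions.

Beyond the banal case, pairs of type II have been studied by Moss and Trias \cite{MT23} and by Droschl \cite{Dro26a}. For type I, \cite{Tri25} proves ($\Theta_1$) when $p$ is odd and neither group is metaplectic. It also gives a counterexample: when $\ell\mid q-1$, where $q$ is the residual cardinality, the lift to $\mathrm{SL}_2$ of the trivial representation of a large orthogonal group is a sum of two irreducible representations.

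\subsection*{Results for all $\ell\neq p$}

The first assertion needs no hypothesis.

\begin{theorem}\label{A}
For every $\ell\neq p$ and every irreducible representation $\pi$ of $G$ or $H$, the representation $\Theta(\pi)$ has finite length.
\end{theorem}

The other two hold once we set aside what comes from smaller pairs.

\begin{defn}
An irreducible representation of $H$ is \emph{old} (relative to $V$) if it is a subquotient of $\omega_{V_1,V'}\otimes\nu$, where $\nu$ is a character of $H$ and $V_1$ is a space of the same kind as $V$ with $\dim V_1<\dim V$. Otherwise it is \emph{new}.
\end{defn}

The trivial representation in the counterexample above is old. Our main result shows that old representations are the only obstruction.

\begin{theorem}[Howe duality at first occurrence]\label{B}
Suppose $\dim V\leq\dim V'$, and let $\ell\neq p$ be arbitrary. Let $\sigma$ be a new irreducible representation of $H$ with $\Theta(\sigma)\neq0$.
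\begin{enumerate}[label=\textup{\alph*)}]
\item $\Theta(\sigma)$ has a unique irreducible quotient $\pi=\theta(\sigma)$, and $\pi$ occurs in it with multiplicity one.
\item $\sigma$ occurs in $\Theta(\pi)$ with multiplicity one, and all the other composition factors of $\Theta(\pi)$ are old.
\end{enumerate}
In particular $\theta$ is injective on the new representations with non-zero lift.
\end{theorem}

The inequality on dimensions only names the larger member, so the theorem applies to every orthogonal--symplectic pair. At the two ends of the range we can say which representations take part. In equal rank we get a modular form of the Shimura--Waldspurger correspondence of \cite{GS12}.

\begin{theorem}\label{C}
Suppose $\ell\neq2,p$, and let $\dim V=2m>0$ and $\dim V'=2m+1$. If $\sigma$ is a new irreducible representation of $\mathrm O(V')$, then $\Theta(\sigma)$ or $\Theta(\sigma\otimes\det)$ is non-zero. If $V'$ is split, every generic irreducible representation is new.
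\end{theorem}

At the other end, Howe's notion of rank is available; it is recalled in Section \ref{rank}. Let $\Rep(H)_{\leq d}$ and $\Rep(H)_{<d}$ be the categories of smooth representations of rank at most $d$ and less than $d$. Let $A$ be trivial if $V'$ is symplectic, and let $A=\{\pm1\}\times F^\times/F^{\times2}$ if $V'$ is orthogonal. In the second case $H$ maps to $A$ by the determinant and the spinor norm.

\begin{theorem}[Stable range]\label{D}
Let $d=\dim V$, suppose that the Witt index $n$ of $V'$ is at least $d$, and let $\ell\neq p$ be arbitrary.
\begin{enumerate}[label=\textup{\alph*)}]
\item For every irreducible representation $\pi$ of $G$, the lift $\Theta(\pi)$ has exactly one new composition factor $\eta(\pi)$, counted with multiplicity. The map $\eta$ is injective.
\item Suppose $n\geq d+1$ if $V'$ is symplectic and $n\geq d+2$ if $V'$ is orthogonal. Theta lifting induces an equivalence of categories
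\[
\prod_V\Rep\big(U(V)\times A\big)\ \simeq\ \Rep(H)_{\leq d}\,/\,\Rep(H)_{<d},
\]
where $V$ runs over the spaces of dimension $d$ and $U(V)$ is the corresponding group $G$. The irreducible representations of $H$ of rank $d$ are the $\eta(\pi)\otimes\nu$, for a unique space $V$, a unique $\pi$ and a unique character $\nu$ of $A$.
\end{enumerate}
\end{theorem}

Finally we come to congruences. We write $r_\ell$ for semisimplified reduction modulo $\ell$, and $[M:\sigma]$ for a Jordan--H\"older multiplicity.

\begin{theorem}[Reduction modulo $\ell$]\label{E}
Suppose $\dim V\leq\dim V'$, and let $\ell\neq p$ be a prime. Let $\Pi$ be an integral absolutely irreducible $\ell$-adic representation of $G$. Then $\Theta(\Pi)$ is integral, and for every new irreducible $\overline{\mathbb F}_\ell$-representation $\sigma$ of $H$,
\[
[r_\ell\,\Theta(\Pi):\sigma]=\sum_\pi\,[r_\ell\,\Pi:\pi]\,[\Theta(\pi):\sigma].
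\]
In the stable range $\eta$ preserves decomposition numbers: $[r_\ell\,\eta(\Pi):\eta(\pi)]=[r_\ell\,\Pi:\pi]$.
\end{theorem}

This answers, for the new constituents, the questions raised at the end of \cite[\S5.3]{Tri20}. The prime $\ell$ may be non-banal, $p$ may be $2$, and $\Pi$ need not be cuspidal.

\begin{rem}
One case is left open. Outside the stable range, if all the irreducible quotients of $\Theta(\pi)$ are old, we do not prove that $\Theta(\pi)$ has at most one new composition factor. We also do not treat unitary or quaternionic pairs, or fields $F$ of positive characteristic.
\end{rem}

\paragraph{Origin of the methods.} Theorems \ref{B} and \ref{E} rest on one structural fact, Theorem \ref{proj}: as a representation of $G$, the Weil representation is projective modulo old representations of $H$. This replaces the projectivity of cuspidal representations used in the banal case. We deduce it from the classification of representations of small rank, applied to the doubled group of $H$. That group is always in the stable range with respect to $G$.

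Several of the ideas have known antecedents. Rank is due to Howe \cite{How82}, and complex unitary representations of small rank were classified by Li \cite{Li89b}. Our proof for smooth representations is different and uses no unitarity. Selecting a new constituent in a theta lift, and the letter $\eta$, come from the work of Gurevich and Howe on finite groups \cite{GH17}; see also \cite{GLT20}. Integration of matrix coefficients of $\omega$ goes back to Li \cite{Li89a} and He \cite{He00}. The joint use of Rallis' theorem and the MVW involution is as in \cite{GT16}. The proof of Theorem \ref{A} is a coarse version of the lattice arguments of \cite[Chap.~5]{MVW87}, \cite{Wal90} and \cite{Pan02}.

\subsection*{Contents}

Section \ref{prelim} fixes notation and proves Rallis' theorem over $R$. Section \ref{rank} classifies the representations of small rank, and Section \ref{finite} proves Theorem \ref{A}. The projectivity theorem is in Section \ref{projsec}. Theorems \ref{B}, \ref{C} and \ref{D} are proved in Section \ref{howe}, and Theorem \ref{E} in Section \ref{reduction}.

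\tableofcontents

\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}

We write $\cO_F$ for the ring of integers of $F$ and $\varpi$ for a uniformizer. We fix a non-trivial smooth character $\psi:F\to R^\times$. Representations are smooth. Haar measures have values in $R$ and give non-zero volume to open pro-$p$ subgroups. The space of locally constant, compactly supported functions on $Z$ is $\cS(Z)$. Coinvariants under a group $Q$ are written $M_Q$; this functor is exact when $Q$ is unipotent.

A \emph{space} carries a non-degenerate symmetric or alternating form, and $V^-$ is $V$ with the opposite form. The group $U(V)$ is $\mathrm O(V)$ in the first case and the metaplectic double cover of $\mathrm{Sp}(V)$ in the second. Throughout, $V$ and $V'$ are of opposite kinds, and
\[
G=U(V),\qquad H=U(V'),\qquad d=\dim V,\qquad d'=\dim V'.
\]
The Weil representation $\omega=\omega_{V,V'}$ is that of \cite{Tri20}, normalized so that the orthogonal member acts linearly in Schr\"odinger models. The kernel of the double cover acts on it by the sign $(-1)^m$, where $m$ is the dimension of the orthogonal space. All representations of the metaplectic member are required to have this sign in $R$.

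The Hecke algebra $\cH(G)$ consists of the functions in $\cS(G)$ having the same sign. Integrals are taken over the underlying linear group. A compact open subgroup $K$ is \emph{small} if it is pro-$p$ and injects into the linear group; its idempotent is $e_K$. The involution $\check f(g)=f(g^{-1})$ turns left modules into right modules. For a representation $\tau$ of $G$ we put
\[
\vartheta(\tau)=(\omega\otimes\tau)_G=\tau\otimes_{\cH(G)}\omega ,
\]
so that $\Theta(\pi)=\vartheta(\pi^\vee)$ for irreducible $\pi$. The representation $\omega^-=\omega_{V,V'^-}=\omega_{V^-,V'}$ is paired with $\omega$ by a non-degenerate $G\times H$-invariant form $\langle\,,\rangle$.

We use the following known facts, valid for all $\ell\neq p$.
\begin{enumerate}[label=(F\arabic*)]
\item A representation of a Heisenberg group with central character $\psi$ is a multiple of a fixed irreducible one, whose endomorphisms are scalar \cite[\S2]{Tri20}.
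\item Irreducible representations are admissible and satisfy Schur's lemma \cite[II.2.8]{Vig96}, \cite[\S1]{Tri25}. For the orthogonal and symplectic groups, finitely generated admissible representations have finite length, and so do the Jacquet modules of irreducible representations \cite[II.5]{Vig96}.
\item (MVW involution.) Let $\delta$ be the identity on the orthogonal member, and the automorphism induced by a similitude of factor $-1$ on the metaplectic member. Then $\sigma^\delta\simeq\sigma^\vee$ for every irreducible representation $\sigma$ of either member \cite[\S2]{Tri25}.
\end{enumerate}
Such a similitude is an isometry from $V\otimes V'$ to its opposite, so $\omega^\delta\simeq\omega^-$.

\subsection{Models of the Weil representation}\label{models}

Let $X\subset V'$ be isotropic and write $V'=X\oplus V'_X\oplus X^*$. The stabilizer $P(X)$ of $X$ has Levi factors $\GL(X)$ and $H_X=U(V'_X)$, and unipotent radical $N(X)$. Let $Z(X)\subset N(X)$ be the abelian subgroup acting trivially on $X^\perp$. Then $N(X)/Z(X)=X\otimes V'_X$. The characters $\psi_\beta$ of $Z(X)$ are indexed by the possibly degenerate forms $\beta$ on $X$ of the same kind as $V$.

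For $x\in\Hom(X,V)$, let $\mu(x)$ be the pull-back of the form of $V$. The mixed model (see \cite[\S3.2]{Tri20} and \cite{MVW87}) is
\[
\omega_{V,V'}=\cS(\Hom(X,V))\otimes\omega_{V,V'_X}.
\]
We view its elements as functions of $x$. The actions are as follows.
\begin{itemize}
\item For $g\in G$ we have $(g\phi)(x)=g\cdot\phi(g^{-1}x)$, and $H_X$ acts on the values.
\item For $a\in\GL(X)$ we have $(a\phi)(x)=\chi(a)\phi(xa)$, where $\chi$ is a character of the inverse image of $\GL(X)$ in $H$.
\item The group $N(X)$ acts on the value at $x$ through a homomorphism to the Heisenberg group of $V\otimes V'_X$. This homomorphism induces $x\otimes1$ on $X\otimes V'_X$, and $Z(X)$ acts by $\psi_{\mu(x)}$.
\end{itemize}
The same description holds with $V$ and $V'$ exchanged.

For a representation $M$ of $H$, let $M_{X,\beta}$ be the $\psi_\beta$-coinvariants of $Z(X)$. Each compact open set $\cU$ of forms gives an idempotent $e_\cU$ of $\cS(Z(X))$. It acts on $M_{X,\beta}$ by $1$ if $\beta\in\cU$ and by $0$ otherwise. A vector is zero if all its images in the spaces $M_{X,\beta}$ are zero.

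\subsection{Doubling}\label{doubling}

Let $V^\square=V\oplus V^-$, with diagonal Lagrangian $\Delta$. Then $\omega_{V^\square,V'}=\omega\otimes\omega^-$. In the model $\cS(\Hom(\Delta,V'))$ the group $H$ acts linearly. Evaluation at $0$ is the pairing $\langle\,,\rangle$, up to a scalar, since both are invariant under the Lagrangian $\Delta\otimes V'$ of the Heisenberg group. The orbit of $\Delta$ under $G\times1$ is free, for the linear group, and is open and dense in the variety of Lagrangians.

The next result is Rallis' theorem \cite{Ral84}, \cite[Chap.~3]{MVW87}. We include the proof because we need it in every characteristic.

\begin{lem}\label{rallis}
Let $\Phi\in\omega_{V^\square,V'}$. If $(g\Phi)(0)=0$ for all $g\in G\times1$, then $\Phi$ has zero image in the $H$-coinvariants.
\end{lem}

\begin{proof}
By density, $(g\Phi)(0)=0$ for all $g\in U(V^\square)$. This property is unchanged if we add to $\Phi$ an element $\Psi-h\Psi$ with $h\in H$. Suppose that $\Phi$ vanishes on the maps of rank less than $j$, and let $Y_j$ be the set of maps of rank $j$. We show that $\Phi|_{Y_j}$ is zero in $\cS(Y_j)_H$. We can then modify $\Phi$ so that it also vanishes on $Y_j$, and the lemma follows by induction on $j$.

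By Witt's theorem, the $H$-orbits in $Y_j$ are the fibres of $x\mapsto(\ker x,\mu(x))$. By localization on the target of this map, it suffices to treat the restriction of $\Phi$ to one orbit. The coinvariants of the functions on an orbit have dimension at most one. So it suffices to find a non-zero invariant measure on the orbit that kills $\Phi$.

Fix the kernel $C$. The restriction of $\Phi$ to $\Hom(\Delta/C,V')$ is supported on the injective maps, where $\mu$ is a submersion. Integration along the fibres of $\mu$ uses non-zero $H$-invariant measures, and it produces a locally constant function with compact support. The Fourier transform of that function is
\[
z\longmapsto\int_{\Hom(\Delta/C,V')}\psi_{\mu(x)}(z)\,\Phi(x)\,dx .
\]
Up to a non-zero scalar this is $(w z\Phi)(0)$, where $w\in U(V^\square)$ is a Weyl element acting by a partial Fourier transform. It vanishes, so all the fibre integrals vanish.
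\end{proof}

\section{Representations of small rank}\label{rank}

The \emph{rank} of a representation $M$ of $H$ is the largest rank of a form $\beta$, on an isotropic subspace $X$, such that $M_{X,\beta}\neq0$. Restricting $\beta$, we may test on non-degenerate forms only. Extending $\beta$, we may instead test on one maximal isotropic subspace only. In this section $n$ is the Witt index of $V'$, and $d\leq n$.

\subsection{The Fourier--Jacobi functor}

Fix an isotropic subspace $X$ of dimension $d$ and an isomorphism $x_0:X\to V$, and put $\beta=\mu(x_0)$. The group $N(X)$ acts on $M_{X,\beta}$ through the Heisenberg group of $V\otimes V'_X$. By (F1),
\[
M_{X,\beta}=\omega_{V,V'_X}\otimes\FJ_V(M),\qquad \FJ_V(M)=\Hom_{N(X)}(\omega_{V,V'_X},M_{X,\beta}),
\]
and $\FJ_V$ is exact. The stabilizer of $(X,\beta)$ is generated by $N(X)$, by $H_X$, and by the isometry group of $\beta$. We identify the last group with that of $V$ and twist its action by $\chi^{-1}$. In this way $\FJ_V(M)$ becomes a representation of $G\times H_X$. A representation of rank at most $d$ has rank less than $d$ if and only if $\FJ_V$ kills it for every $V$ of dimension $d$.

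\begin{lem}\label{FJtheta}
The representation $\vartheta(\tau)$ has rank at most $d$. There is a natural isomorphism $\FJ_V(\vartheta(\tau))\simeq\tau$, with $H_X$ acting trivially. If $V_1\not\simeq V$ has dimension $d$, then $\FJ_{V_1}(\vartheta(\tau))=0$.
\end{lem}

\begin{proof}
In the mixed model, $\omega_{X,\beta}$ is the space of functions on $\mu^{-1}(\beta)$. This set is empty when $\beta$ has rank greater than $d$, or has rank $d$ and is not of the type of $V$. For $\beta=\mu(x_0)$ it is the free orbit of $x_0$ under the isometry group of $V$. Hence $(\omega_{X,\beta}\otimes\tau)_G=\omega_{V,V'_X}\otimes\tau$, and the formulas of Section \ref{models} give the actions.
\end{proof}

For the rest of the section we assume
\begin{equation}\tag{$*$}\label{star}
n\geq d+1\ \text{ if $V'$ is symplectic},\qquad n\geq d+2\ \text{ if $V'$ is orthogonal}.
\end{equation}
Let $H^+\subset H$ be the subgroup generated by all the $Z(Y)$, and define $H_X^+$ likewise. In the symplectic case $H^+=H$ and $H_X^+=H_X$. In the orthogonal case both are the common kernels of the determinant and the spinor norm, because the Witt indices are at least $2$. In both cases $H_X/H_X^+=H/H^+=A$.

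\begin{lem}\label{plus}
If $M$ has rank at most $d$, then $H_X^+$ acts trivially on $\FJ_V(M)$.
\end{lem}

\begin{proof}
Let $Y_1\subset V'_X$ be isotropic and let $\gamma_1$ be a form on $Y_1$. Put $Y=X\oplus Y_1$ and $\gamma=\beta\oplus\gamma_1$. The group $Z(Y)$ is the product of $Z(X)$, $X\otimes Y_1$ and $Z(Y_1)$. Taking coinvariants of $\omega_{V,V'_X}$ under $X\otimes Y_1$ amounts to evaluating at $0\in\Hom(Y_1,V)$, and $Z(Y_1)$ acts trivially on that value. Therefore
\begin{equation}\label{MY}
M_{Y,\gamma}=\omega_{V,V'_Y}\otimes\FJ_V(M)_{Y_1,\gamma_1}.
\end{equation}
The left side vanishes when $\gamma_1\neq0$. So $Z(Y_1)$ acts trivially on $\FJ_V(M)$.
\end{proof}

Thus $\FJ_V(M)$ is a representation of $G\times A$. When $H$ is metaplectic, the same argument applies to a representation $M$ of rank at most $d$ and of either sign. It shows that $\FJ_V(M)=0$ unless the sign of $M$ is $(-1)^d$.

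\subsection{Extending subrepresentations}

\begin{prop}\label{extend}
Let $M$ have rank at most $d$, and let $E\subset\FJ_V(M)$ be stable under $G\times A$. There is a subrepresentation $M_E\subset M$ with $\FJ_V(M_E)=E$, and with $\FJ_{V_1}(M_E)=\FJ_{V_1}(M)$ for every other space $V_1$ of dimension $d$.
\end{prop}

\begin{proof}
The subspace $E_{X,\beta}=\omega_{V,V'_X}\otimes E$ of $M_{X,\beta}$ is stable under the stabilizer of $(X,\beta)$. By translation, it defines a subspace $E_{X,\beta}$ for every pair $(X,\beta)$ isometric to $V$. Say that $m\in M$ is \emph{good at} $(X,\beta)$ if its image lies in $E_{X,\beta}$. The vectors that are good at all such pairs form a subrepresentation $M_E$. We must show that it is large enough.

\emph{Step 1: passing to dimension $d+1$.} Let $Y$ be isotropic of dimension $d+1$. Let $\Sigma_Y$ be the set of forms $\gamma$ on $Y$ whose quotient by the radical is isometric to $V$. It is one orbit under $\GL(Y)$. Take $\gamma\in\Sigma_Y$, with radical $Y_1$, and a complement $X$ of $Y_1$. Let $E_{Y,\gamma}$ be the image of $E_{X,\gamma|X}$ in $M_{Y,\gamma}$. We claim that it does not depend on $X$.

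The complements are permuted transitively by the unipotent group $\Hom(X,Y_1)\subset\GL(Y)$, which fixes $\gamma$. It suffices to show that this group acts trivially on $M_{Y,\gamma}$. Take a square $t\neq1$ in $\GL(Y_1)=F^\times$. It lies in $H_X^+$, so by \eqref{MY} and Lemma \ref{plus} it acts on $M_{Y,\gamma}$ by a scalar. Hence its commutators with the elements $u\in\Hom(X,Y_1)$ act trivially. These commutators are the $(t-1)u$, and they fill the group. This proves the claim.

We may now speak of $m$ being good at $(Y,\gamma)$. Since $m$ is smooth and $\Sigma_Y$ is an orbit, this property is locally constant in $\gamma$.

\emph{Step 2: comparing $X$ and $Y$.} For $X\subset Y$, the mixed model gives
\[
M_{X,\beta}=\cS(V)\otimes\omega_{V,V'_Y}\otimes\FJ_V(M).
\]
By Lemma \ref{plus}, $Z(Y)$ acts on the value at $y\in V$ by the character attached to $\mu(x_0\oplus y)$. These forms are exactly the extensions of $\beta$ that lie in $\Sigma_Y$. So $m$ is good at $(X,\beta)$ if and only if it is good at $(Y,\gamma)$ for every extension $\gamma\in\Sigma_Y$ of $\beta$.

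\emph{Step 3: propagation.} Suppose that $m$ is good at every element of $\Sigma_Y$. Let $Y'$ be isotropic of dimension $d+1$, meeting $Y$ in a subspace $X$ of dimension $d$. By Step 2, $m$ is good at $(Y',\gamma')$ whenever $\gamma'\in\Sigma_{Y'}$ is non-degenerate on $X$. Such forms are dense in $\Sigma_{Y'}$, so $m$ is good at every element of $\Sigma_{Y'}$.

Any two isotropic subspaces $Y\neq Y'$ of dimension $d+1$ are joined by a chain of such moves. Indeed, take $y\in Y'\smallsetminus Y$ and a hyperplane $X$ of $Y$ with $Y\cap Y'\subset X\subset y^\perp$. Then $X+Fy$ meets $Y'$ in a larger subspace than $Y$ does. It follows that, for one fixed $Y$, a vector lies in $M_E$ if and only if it is good at every element of $\Sigma_Y$.

\emph{Step 4: conclusion.} Let $\gamma\in\Sigma_Y$, and let $m\in M$ lift a given element of $E_{Y,\gamma}$. Choose a compact open neighbourhood $\cU$ of $\gamma$ such that $m$ is good at each point of $\cU\cap\Sigma_Y$. Then $e_\cU m$ lies in $M_E$ and has the same image as $m$. So $(M_E)_{Y,\gamma}=E_{Y,\gamma}$, and \eqref{MY} gives $\FJ_V(M_E)=E$. A form of rank $d$ and of another type has a neighbourhood $\cU$ disjoint from $\Sigma_Y$. Then $e_\cU M\subset M_E$, which gives the last assertion.
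\end{proof}

\subsection{Classification}

If $\tau$ is a representation of $G\times A$, we let $H$ act on $\vartheta(\tau)=(\omega\otimes\tau)_G$ through both factors. The groups $N(X)$ and the isometry group of $\beta$ map trivially to $A$. So Lemma \ref{FJtheta} gives $\FJ_V(\vartheta(\tau))\simeq\tau$ as representations of $G\times A$.

\begin{theo}\label{equiv}
Under \eqref{star}, the functor $\FJ=(\FJ_V)_{\dim V=d}$ induces an equivalence
\[
\Rep(H)_{\leq d}/\Rep(H)_{<d}\ \simeq\ \prod_V\Rep(U(V)\times A),
\]
with quasi-inverse given by $\vartheta$. It induces a bijection between the irreducible representations of rank $d$ and the simple objects of the product.
\end{theo}

\begin{proof}
The functor is exact and its kernel is $\Rep(H)_{<d}$, so it is faithful on the quotient. We have just seen that $\vartheta$ is a right inverse. Let $\varphi:\FJ(M)\to\FJ(M')$ be a morphism. Apply Proposition \ref{extend} for each $V$ and intersect the results. We obtain a subrepresentation $D\subset M\oplus M'$ such that $\FJ(D)$ is the graph of $\varphi$. Then $D\to M$ is invertible in the quotient category, and $M\leftarrow D\to M'$ induces $\varphi$. So the functor is full.

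If $M$ is irreducible of rank $d$, then $\FJ(M)$ is simple by Proposition \ref{extend}. If $M$ and $M'$ are irreducible of rank $d$ and $\varphi$ is an isomorphism, then $D$ is the graph of an isomorphism $M\simeq M'$. Finally, let $\tau$ be simple. Choose $m\in\vartheta(\tau)$ with non-zero image in $\vartheta(\tau)_{X,\beta}$. The subrepresentation $M_1$ that it generates has $\FJ(M_1)=\tau$. The sum $M_2$ of the subrepresentations of $M_1$ of rank less than $d$ has rank less than $d$. Every subrepresentation of $M_1/M_2$ other than $0$ has rank $d$. We show below (Theorem \ref{A}, whose proof does not use the present theorem) that $\vartheta(\tau)$ has finite length. Hence $M_1/M_2$ has an irreducible subrepresentation, and its image under $\FJ$ is $\tau$.
\end{proof}

The following consequence is the one used later. It does not assume \eqref{star} for $d$ itself.

\begin{cor}\label{filtration}
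Let $d\leq n$, with $d$ even if $V'$ is orthogonal. There is an integer $N\geq1$, depending only on $d$ and $F$, with the following property. Every representation $M$ of $H$ of rank less than $d$ has a filtration of length at most $N$, each layer of which is a subquotient of a direct sum of copies of some $\omega_{V_1,V'}\otimes\nu$ with $\dim V_1<d$.
\end{cor}

\begin{proof}
Condition \eqref{star} holds for every space $V_1$ of dimension less than $d$. List the finitely many such spaces by increasing dimension. We use induction on the last $V_1$ in the list for which $\tau=\FJ_{V_1}(M)$ is non-zero.

Put $M'=(\omega_{V_1,V'}\otimes\tau)_{U(V_1)}$. Proposition \ref{extend} gives $D\subset M\oplus M'$ such that $\FJ_{V_1}(D)$ is the diagonal. Let $M_1\subset M$ be the projection of $D$, and let $M_2=D\cap M$. The representations $M_2$ and $M/M_1$ are killed by $\FJ_{V_1}$, so the induction applies to them. The quotient $M_1/M_2$ is a subquotient of $M'$. Finally, $\tau$ has a filtration of length at most $|A|$ on whose layers $A$ acts by characters. This induces a filtration of $M'$ of the required form.
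\end{proof}

\section{Finiteness of the $\Theta$-lift}\label{finite}

In the next proposition the coefficient ring $\Lambda$ is either $R$ or the discrete valuation ring $\cO$ of Section \ref{reduction}.

\begin{prop}\label{fg}
If $K\subset G$ is small, then $\omega^K$ is a finitely generated $\Lambda[H]$-module. The same holds with $G$ and $H$ exchanged.
\end{prop}

\begin{proof}
We may shrink $K$, because $\omega^K=e_K\omega^{K'}$ for $K'\subset K$. Identify $V\otimes V'$ with $\mathbb W=\Hom(V,V')$. Its symplectic form $(\,,)$ is a multiple of $\operatorname{tr}(w_1^*w_2)$. Let $\rho(w)$ be the Heisenberg operators on $\omega$. They satisfy
\[
\rho(w)\rho(w')=\psi(\tfrac12(w,w'))\rho(w+w'),\qquad g\rho(w)g^{-1}=\rho(g\cdot w).
\]

Call a lattice of $V'$ integral if its scalar products lie in $\cO_F$ and the products of its vectors with themselves lie in $2\cO_F$. Every integral lattice lies in a maximal one, and the maximal ones are conjugate under $H$. This is \cite[91:2]{OM63} for orthogonal spaces; for symplectic spaces the maximal ones are the self-dual lattices. Fix a maximal one $L'$ and a lattice $L\subset V$, and put $\LL_j=\varpi^j\Hom(L,L')$.

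Fix $i$ so large that $\rho$ restricts to a representation of $\LL_i$. For $j\geq i$, the fixed vectors $\omega^{\LL_j}$ form a finitely generated $\Lambda$-module, and these modules exhaust $\omega$. Shrink $K$ so that it acts trivially on $\omega^{\LL_i}$. Put $\omega_j=\sum_{h\in H}h\,\omega^{\LL_j}$. Since $e_K$ commutes with $H$, it suffices to prove that
\[
e_K\,\omega^{\LL_j}\subset e_K\,\omega_{j-1}\quad\text{for all large }j .
\]
Below, the constants $c_1,c_2,\dots$ do not depend on $j$.

Decompose $\omega^{\LL_j}$ into eigenspaces for $\LL_i$. This shows that it is spanned by vectors $v=\rho(w)v_0$ with $v_0\in\omega^{\LL_i}$ and $w\in\LL_{-j-c_1}$. Let $x$ belong to the Lie algebra $\mathfrak g$ of $G$ and satisfy $xL\subset\varpi^{j+c_2}L$. If $c_2$ and $j$ are large, the element $k=(1+x/2)(1-x/2)^{-1}$ lifts to $K$ and $k\cdot w-w\in\LL_i$. Hence
\[
kv=\rho(k\cdot w)v_0=\psi(\tfrac12(k\cdot w,w))\,v=\psi(-\tfrac12(wx,w))\,v .
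\]
The last equality holds because the terms of degree at least two in $x$ are killed by $\psi$ once $c_2$ is large. If one of these scalars differs from $1$, then $e_Kv=0$.

Suppose that they all equal $1$. The element $w^*w$ lies in $\mathfrak g$, on which the trace form is non-degenerate. It follows that the scalar products on $w(L)$ lie in $\varpi^{-j-c_3}\cO_F$. Put $a=\lceil j/2\rceil+c_4$ with $c_4$ large. The lattice $\varpi^aw(L)+\varpi^aL'$ is then integral, so it lies in $hL'$ for some $h\in H$. Thus $w\in h\LL_{-a}$. Taking duals in $\varpi^aL'\subset hL'$ gives $hL'\subset\varpi^{-a-c_5}L'$.

For $c_6$ large, the lattice $h\LL_{a+c_6}$ is therefore contained in $\LL_i$ and pairs trivially with $w$ under $\psi$. So it fixes $v$, and $v\in\omega_{a+c_6}$. For large $j$ we have $a+c_6<j$, which completes the proof.
\end{proof}

\begin{cor}\label{adm}
If $\tau$ is admissible, so is $\vartheta(\tau)$. If $\tau$ is finitely generated, so is $\vartheta(\tau)$.
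\end{cor}

\begin{proof}
Let $K'\subset H$ be small. Then $\omega^{K'}$ is a quotient of some $(\cH(G)e_K)^m$, so $\vartheta(\tau)^{K'}$ is a quotient of $(\tau^K)^m$. If $\tau$ is generated by $m$ vectors fixed by $K$, then $\vartheta(\tau)$ is a quotient of $(\omega^K)^m$.
\end{proof}

\begin{lem}\label{mplength}
A finitely generated admissible $R$-representation $\tau$ of a metaplectic group has finite length.
\end{lem}

\begin{proof}
Regard the group as $G$, and choose an orthogonal space $V'$ whose dimension has the appropriate parity and whose Witt index is at least $d$. By Corollary \ref{adm} and (F2), $\vartheta(\tau)$ has finite length. By Lemma \ref{FJtheta}, a subrepresentation $\tau_1\subset\tau$ is recovered by applying $\FJ_V$ to the image of $\vartheta(\tau_1)$ in $\vartheta(\tau)$. So the length of $\tau$ is at most that of $\vartheta(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
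Combine Corollary \ref{adm} with (F2) or Lemma \ref{mplength}. The same argument shows that $\vartheta$ preserves finite length.
\end{proof}

\section{Projectivity modulo old representations}\label{projsec}

From now on $1\leq d\leq d'$; the case $d=0$ of the theorems is trivial. The group $H$ has finitely many characters, all quadratic, since a metaplectic group is perfect and an orthogonal group is generated by reflections. So there are finitely many representations $\omega_{V_1,V'}\otimes\nu$ with $\dim V_1<d$ and with the same sign as $\omega$. Let $\omega_<$ be their direct sum, and let $\fb\subset\cH(H)$ be its annihilator. This is a two-sided ideal. It satisfies $\check\fb=\fb$, because the family is stable under $V_1\mapsto V_1^-$.

\begin{lem}\label{old}
An irreducible representation $\sigma$ is old if and only if $\fb\sigma=0$. If it is new, then $\fb\sigma=\sigma$.
\end{lem}

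\begin{proof}
Old representations are killed by $\fb$. Conversely, suppose $\fb\sigma=0$. Take a small $K$ on which all the $\nu$ are trivial and such that $\sigma^K\neq0$. By Proposition \ref{fg}, $\omega_<^K$ is generated by finitely many vectors $v_1,\dots,v_m$ under the groups $U(V_1)$, and these groups commute with $H$. So $f\mapsto(fv_i)_i$ embeds $\cH(H)e_K/\fb e_K$ in $\omega_<^m$. Since $\sigma$ is a quotient of $\cH(H)e_K/\fb e_K$, it is old. The last assertion follows from irreducibility.
\end{proof}

Let $\omega^c$ be the set of $\phi\in\omega$ such that, for all $\phi'\in\omega^-$, the function
\[
c(\phi\otimes\phi'):g\longmapsto\langle\phi,g\phi'\rangle
\]
has compact support on $G$. It is a $G\times H$-subrepresentation of $\omega$. The map $c:\omega^c\otimes\omega^-\to\cH(G)$ is a morphism of $\cH(G)$-bimodules. Its image is a two-sided ideal, which we call $J$.

\begin{lem}\label{compact}
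We have $\fb\,\omega\subset\omega^c$.
\end{lem}

\begin{proof}
We may assume that $V$ is isotropic, as $G$ is compact otherwise. By the Cartan decomposition, $G=CT^+C$. Here $C$ is compact, and $T^+$ consists of the elements $a=(a_1,\dots,a_r)$ of a maximal split torus with $|a_1|\leq\dots\leq|a_r|\leq1$. The space $\fb\omega$ is $G$-stable and $C$ has finite orbits on smooth vectors. So it suffices to show, for $\phi\in\fb\omega$ and $\phi'\in\omega^-$, that $\langle a\phi,\phi'\rangle=0$ when $|a_1|$ is small.

Use the mixed model $\cS(V')\otimes\omega_{V_1,V'}$ attached to the isotropic line on which $a$ acts by $a_1$. Here $\dim V_1=d-2$. Evaluation at $0$ is $H$-equivariant, so it kills $\fb\omega$. Hence $\phi$ vanishes on a neighbourhood $B$ of $0$, and $a\phi$ vanishes on $a_1^{-1}B$. When $|a_1|$ is small this set contains the support of $\phi'$.
\end{proof}

\begin{theo}\label{proj}
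Let $N$ be the integer of Corollary \ref{filtration}.
\begin{enumerate}[label=\textup{\alph*)}]
\item For each $f\in\fb^N$ there are finitely many $v_i\in\omega$ and $v_i'\in\omega^-$ such that
\[
f\phi=\sum_i c(\phi\otimes v_i')\,v_i\qquad\text{for all }\phi\in\omega^c .
\]
\item Each $f\in\fb^{N+1}$ acts on $\omega$ by a $G$-endomorphism that factors through a finitely generated projective representation of $G$. Moreover $\fb^{N+1}\omega\subset J\omega$.
\end{enumerate}
\end{theo}

\begin{proof}
We double $V'$. Put $H^\square=U(V'^\square)$, and let $\Delta\subset V'^\square$ be the diagonal. Put
\[
\Omega=\omega\otimes\omega^-=\cS(\Hom(\Delta,V)),\qquad \Omega^-=\omega^-\otimes\omega .
\]
The group $G$ acts linearly in this model, and $\Omega$ is paired with $\Omega^-$ by integration.

Let $\cD$ be the representation of $H^\square$ on the $G$-invariant linear forms on $\Omega$ that are smooth under $H^\square$. Suppose that $\Phi'\in\Omega^-$ is such that $g\mapsto\langle g\Phi,\Phi'\rangle$ has compact support for every $\Phi$. It then defines an element of $\cD$, namely
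\[
\Phi\longmapsto\int_G\langle g\Phi,\Phi'\rangle\,dg .
\]
These elements form a subrepresentation $\cD^0$.

\emph{The quotient $\cD/\cD^0$ has rank less than $d$.} Let $\xi\in\cD$, and let $\cU$ be a compact open set of forms on $\Delta$, all of rank at least $d$. We must show that $e_\cU\xi\in\cD^0$.

The distribution $e_\cU\xi$ is supported on $\mu^{-1}(-\cU)$. This set lies in the open set $X^0$ of surjective maps $\Delta\to V$. The group $\GL(\Delta)$ is transitive on $X^0$, and $e_\cU\xi$ is fixed by an open pro-$p$ subgroup of it. So $e_\cU\xi$ is integration against a locally constant $G$-invariant function $\varphi$ on $X^0$.

The map $\mu$ makes $X^0$ a locally trivial principal bundle, under the isometry group of $V$, over a closed subset of the set of forms of rank at least $d$. The support of $\varphi$ lies over a compact subset of the base. Hence $\varphi(x)=\int_G\Phi'(gx)\,dg$ for some $\Phi'\in\cS(X^0)$. If $C_1\subset X^0$ and $C_2\subset\Hom(\Delta,V)$ are compact, the set of $g$ such that $gC_1$ meets $C_2$ is compact, because the elements of $C_1$ are surjective. So $\Phi'$ defines an element of $\cD^0$, and this element is $e_\cU\xi$.

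\emph{The ideal $\fb^N$ sends $\cD$ into $\cD^0$.} Here $H$ acts through $H\times1$. The Witt index of $V'^\square$ is $d'\geq d$, so Corollary \ref{filtration} applies to $\cD/\cD^0$. The restriction of $\omega_{V_1,V'^\square}\otimes\nu$ to $H\times1$ is a sum of copies of $\omega_{V_1,V'}\otimes\nu|_H$. So $\fb$ kills each of the at most $N$ layers.

\emph{Proof of \textup{a)}.} For $f\in\cH(H)$, define $\xi_f(\phi\otimes\phi')=\langle f\phi,\phi'\rangle$. Up to a scalar, $\xi_f(\Phi)=\int_Hf(h)(h\Phi)(0)\,dh$. Evaluation at $0$ is an eigenform of $P(\Delta)$, and the orbit of $H$ in $P(\Delta)\backslash H^\square$ is open. So $\xi_f$ is obtained by pairing the section $h\mapsto(h\Phi)(0)$ with a smooth section of the dual induced representation, supported on that orbit. Therefore $\xi_f\in\cD$.

If $f\in\fb^N$ and $e_Kf=f$, then $\xi_f=\check f\cdot\xi_{e_K}$ lies in $\cD^0$. Write the corresponding $\Phi'$ as $\sum v_i'\otimes v_i$. Changing $g$ to $g^{-1}$, we get
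\[
\langle f\phi,\phi'\rangle=\int_G\sum_i\langle\phi,gv_i'\rangle\langle gv_i,\phi'\rangle\,dg .
\]
For $\phi\in\omega^c$ each term has compact support, and the right side equals $\langle\sum_ic(\phi\otimes v_i')v_i,\phi'\rangle$. This proves a).

\emph{Proof of \textup{b)}.} It suffices to treat $f=f_1f_2$ with $f_1\in\fb^N$ and $f_2\in\fb$. By Lemma \ref{compact} and a), $f\phi=\sum_ic(f_2\phi\otimes v_i')v_i$ for all $\phi\in\omega$. This lies in $J\omega$. If $K$ is small and fixes the $v_i'$, the formula factors $f$ through a finite sum of copies of $\cH(G)e_K$.
\end{proof}

\section{Howe duality for new representations}\label{howe}

\subsection{The general case}

We need an elementary lemma about ideals. We identify $\pi\otimes\pi^\vee$ with a space of finite rank operators on $\pi$.

\begin{lem}\label{ideal}
Let $\Pi$ be a left $\cH(G)$-module with $J\Pi\neq0$, and let $\Pi'\neq0$ be a right module. Let $\lambda:J\to\Pi\otimes\Pi'$ be a surjective morphism of bimodules.
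\begin{enumerate}[label=\textup{\alph*)}]
\item Every proper submodule of $\Pi$ is killed by $J$.
\item If $\Pi=\pi$ and $\Pi'$ are irreducible, there is an isomorphism $\Pi'\simeq\pi^\vee$ under which $\lambda(j)=\pi(j)$ for all $j\in J$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j,j'\in J$ we have
\begin{equation}\label{swap}
j\,\lambda(j')=\lambda(jj')=\lambda(j)\,j' .
\end{equation}
a) Let $u\in\Pi$ and $0\neq u'\in\Pi'$, and write $u\otimes u'=\lambda(j')$. By \eqref{swap}, $Ju\otimes u'=\Pi\otimes\Pi'j'$. So $Ju$ is either $0$ or $\Pi$.

b) By \eqref{swap} and $J\pi\neq0$, we have $\Pi'J\neq0$. So no non-zero vector of $\Pi'$ is killed by $J$. If $\pi(j)=0$, then \eqref{swap} gives $\lambda(j)J=0$, and hence $\lambda(j)=0$. Thus $\lambda$ factors through $\pi(J)$, which is the whole of the irreducible bimodule $\pi\otimes\pi^\vee$. Schur's lemma concludes the proof.
\end{proof}

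\begin{proof}[Proof of Theorem \ref{B}]
Let $\Pi\neq0$, and let $q:\omega\to\Pi\otimes\sigma$ be a surjective $G\times H$-map. Since $\fb\sigma=\sigma$, Lemma \ref{compact} gives $q(\omega^c)=\Pi\otimes\sigma$, and Theorem \ref{proj} b) gives $J\Pi=\Pi$. Twisting $q$ by $\delta$ and using (F3), we get a surjection $q':\omega^-\to\Pi^\delta\otimes\sigma^\vee$. Contracting $\sigma$ with $\sigma^\vee$ gives an $H$-invariant map
\[
\omega\otimes\omega^-\longrightarrow\Pi\otimes\Pi^\delta,\qquad \phi\otimes\phi'\longmapsto\langle q\phi,q'\phi'\rangle_\sigma .
\]
Its restriction to $\omega^c\otimes\omega^-$ is surjective. By Lemma \ref{rallis}, this restriction vanishes on the kernel of $c$. We obtain a surjective morphism of bimodules $\lambda:J\to\Pi\otimes\Pi^\delta$.

a) Take $\Pi=\Theta(\sigma)$. By Lemma \ref{ideal} a), the vectors killed by $J$ form the unique maximal subrepresentation $\Pi_0$ of $\Pi$. The irreducible quotient $\pi=\Pi/\Pi_0$ satisfies $J\pi=\pi$, so it does not occur in $\Pi_0$.

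b) Now take $\Pi=\pi$. By Lemma \ref{ideal} b), we may identify $\pi^\delta$ with $\pi^\vee$ in such a way that
\begin{equation}\label{zeta}
\pi\big(c(\phi\otimes\phi')\big)=\langle q\phi,q'\phi'\rangle_\sigma\qquad(\phi\in\omega^c,\ \phi'\in\omega^-).
\end{equation}
The map $q$ corresponds to the surjection
\[
\bar q:\Theta(\pi)=\pi^\vee\otimes_{\cH(G)}\omega\longrightarrow\sigma,\qquad u\otimes\phi\longmapsto u(q\phi).
\]
We show that $\fb^{N+1}$ kills $\ker\bar q$. By Lemma \ref{compact}, an element of $\fb\cdot\ker\bar q$ can be written $t=\sum_au_a\otimes\phi_a$ with $\phi_a\in\omega^c$, and it satisfies $\bar q(t)=0$. By \eqref{zeta}, for every $\phi'\in\omega^-$,
\[
\sum_au_a\cdot c(\phi_a\otimes\phi')=\langle\bar q(t),q'\phi'\rangle_\sigma=0\quad\text{in }\pi^\vee .
\]
For $f\in\fb^N$, Theorem \ref{proj} a) now gives
\[
ft=\sum_{a,i}u_a\otimes c(\phi_a\otimes v_i')v_i=\sum_i\Big(\sum_au_a\cdot c(\phi_a\otimes v_i')\Big)\otimes v_i=0 .
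\]
By Lemma \ref{old}, all the composition factors of $\ker\bar q$ are old. This proves b). It also shows that $\pi$ determines $\sigma$, as the only new composition factor of $\Theta(\pi)$.
\end{proof}

\subsection{The stable range}

\begin{proof}[Proof of Theorem \ref{D}]
By Lemma \ref{FJtheta}, $\Theta(\pi)$ has rank at most $d$. Its image under $\FJ_V$ is $\pi^\vee$, and it is killed by $\FJ_{V_1}$ for the other spaces $V_1$ of dimension $d$. These functors are exact. So, counted with multiplicity, exactly one composition factor $\eta(\pi)$ has rank $d$, and $\FJ_V(\eta(\pi))=\pi^\vee$. In particular $\eta$ is injective.

Old representations have rank less than $d$, so $\eta(\pi)$ is new. The other composition factors have rank less than $d$, so they are old by Corollary \ref{filtration}. This proves a). Part b) is Theorem \ref{equiv}, since $\FJ_V(\eta(\pi)\otimes\nu)=\pi^\vee\otimes\nu$.
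\end{proof}

\subsection{Equal rank}

\begin{proof}[Proof of Theorem \ref{C}]
Keep the notation $H^\square$, $\Delta$ and $\Omega$ from the proof of Theorem \ref{proj}. Let $I$ be the representation of $H^\square$ induced, without normalization, from the character $\chi$ of $P(\Delta)$. Let $\mathcal R\subset I$ be the space of functions $h\mapsto(h\Phi)(0)$ with $\Phi\in\Omega$. Since $\det$ is trivial on $P(\Delta)$, we also have $\mathcal R\cdot\det\subset I$.

\emph{Step 1: there is a non-zero $H\times H$-map $I\to\sigma\otimes\sigma^\vee$.} This is the usual doubling argument \cite{KR05}. Let $\mathcal I$ be the deformation of $I$ over $R[T^{\pm1}]$ obtained by multiplying $\chi$ by $T^{\operatorname{val}\circ\det}$. For a representation $M$ of $H\times H$, let $h_i(M)$ be the $i$-th smooth homology group of $M\otimes\sigma^\vee\otimes\sigma$.

The orbits of $H\times H$ on Lagrangians $L$ are indexed by $t=\dim(L\cap V')$, and they filter $\mathcal I$. The open orbit, where $t=0$, contributes $\cS(H)[T^{\pm1}]$, whose $h_0$ is $R[T^{\pm1}]$. Let $t>0$. By Shapiro's lemma, the homology of the corresponding layer is the homology of the stabilizer of $L$. The unipotent radicals of the two parabolic subgroups involved act trivially on the inducing character, so the coefficients may be replaced by Jacquet modules. The element $\varpi\in\GL(L\cap V')$ is central modulo these radicals, so it acts trivially on homology. It acts on the inducing character by a constant times $T^{\pm t}$. On the Jacquet module it satisfies a polynomial equation, by (F2). So the homology of the layer is killed by a non-zero polynomial in $T$.

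The kernel and cokernel of $R[T^{\pm1}]\to h_0(\mathcal I)$ are therefore killed by a non-zero polynomial. Hence $h_0(\mathcal I)$ has a free quotient of rank one. Setting $T=1$ gives $h_0(I)\neq0$, as required.

\emph{Step 2: the quotient $I/(\mathcal R+\mathcal R\cdot\det)$ has rank less than $2m$.} Let $\gamma$ be an alternating form of rank $2m$ on $\Delta$. The $Z(\Delta)$-orbit of a Lagrangian $L$ is determined by $C=L\cap\Delta$. Its stabilizer is $C\wedge\Delta$, on which $\psi_\gamma$ is trivial only if $C$ lies in the radical of $\gamma$. The radical is a line, so there are two such $C$, and $\dim I_{\Delta,\gamma}\leq2$. By \eqref{MY}, which does not use \eqref{star}, we get $\dim\FJ_V(I)\leq2$.

Lemma \ref{rallis}, with the two spaces exchanged, gives $\mathcal R\simeq\Omega_G$. By Lemma \ref{FJtheta}, $\FJ_V(\mathcal R)$ is the trivial character of $H^\square_X=\mathrm O(1,1)$. So $\FJ_V(\mathcal R\cdot\det)$ is the character $\det$. These characters are distinct because $\ell\neq2$, so together they fill $\FJ_V(I)$.

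\emph{Step 3: non-vanishing.} By Step 2 and Corollary \ref{filtration}, $\fb^N$ kills $I/(\mathcal R+\mathcal R\cdot\det)$. Since $\sigma$ is new, the map of Step 1 is non-zero on $\mathcal R$ or on $\mathcal R\cdot\det$. As $\mathcal R$ is a quotient of $\omega\otimes\omega^-$, either $\sigma$ or $\sigma\otimes\det$ is a quotient of $\omega$.

\emph{Step 4: generic representations.} Let $V'$ be split, and let $X$ be maximal isotropic with basis $e_1,\dots,e_m$. By exactness, it suffices to show that $\omega_{V_1,V'}$ has no Whittaker functional when $\dim V_1<2m$.

A generic character is trivial on $Z(X)$. So in the mixed model only the maps $x:X\to V_1$ with isotropic image contribute, and these are not injective. Choose $v=e_i+\sum_{j<i}c_je_j$ in the kernel of $x$. If $i<m$, consider the elements $e_{i+1}\mapsto e_{i+1}+sv$ of $\GL(X)$, for $s\in F$. If $i=m$, consider the elements of $N(X)$ above $v\otimes V'_X$. In both cases these elements fix $x$ and act trivially on the value at $x$, while the generic character is non-trivial on them. So no orbit supports a Whittaker functional, and by localization there is none.
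\end{proof}

\section{Compatibility with reduction modulo $\ell$}\label{reduction}

Let $\ell\neq p$ be a prime and let $R=\overline{\mathbb F}_\ell$. Let $\cO$ be the ring of integers of a finite extension $\mathbb K$ of the fraction field of $W(R)$ that contains the eighth roots of unity. Let $\lambda$ be a uniformizer of $\cO$, and lift $\psi$ to $\cO^\times$. The $\cO$-valued functions in a Schr\"odinger model form a stable lattice $\omega_\cO$ in the Weil representation over $\mathbb K$. Its reduction is $\omega$ \cite[\S3.2]{Tri20}.

An admissible $\mathbb K$-representation is \emph{integral} if it is spanned by a stable admissible $\cO$-submodule, which we call a lattice. Its reduction $r_\ell$ is the semisimplified reduction of a lattice. It does not depend on the lattice, by the Brauer--Nesbitt principle applied to the invariants of each small subgroup.

\begin{proof}[Proof of Theorem \ref{E}]
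Choose a finitely generated lattice $L$ in $\Pi$. Its reduction $\bar L$ has finite length, by (F2) or Lemma \ref{mplength}. Put
\[
M=L^\vee\otimes_{\cH_\cO(G)}\omega_\cO .
\]
Then $M\otimes\mathbb K=\Theta(\Pi)$ and $M/\lambda M=\vartheta(\bar L^\vee)$. By Corollary \ref{adm}, $M$ is admissible. If $M_{\rm tor}$ is its torsion submodule, then $M/M_{\rm tor}$ is a lattice in $\Theta(\Pi)$. In particular $\Theta(\Pi)$ is integral.

By Theorem \ref{proj} b), the ideal $\fb^{N+1}$ kills $\Tor_1^{\cH(G)}(\tau,\omega)$ for every $R$-representation $\tau$ of $G$. So these groups have no new subquotient. We use this twice.

First, it shows that $\tau\mapsto[\vartheta(\tau):\sigma]$ is additive in short exact sequences. Hence
\[
[M/\lambda M:\sigma]=\sum_\pi[\bar L:\pi]\,[\Theta(\pi):\sigma].
\]

Second, consider the exact sequence $0\to\omega_\cO\xrightarrow{\lambda}\omega_\cO\to\omega\to0$. It shows that the $\lambda$-torsion $M[\lambda]$ is a quotient of $\Tor_1^{\cH_\cO(G)}(L^\vee,\omega)$. Since $L^\vee$ is flat over $\cO$, this group equals $\Tor_1^{\cH(G)}(\bar L^\vee,\omega)$. So $[M[\lambda]:\sigma]=0$.

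The invariants of $M_{\rm tor}$ under a small subgroup have finite length over $\cO$. Hence $M[\lambda]$ and $M_{\rm tor}/\lambda M_{\rm tor}$ have the same composition factors. It follows that
\[
[r_\ell\,\Theta(\Pi):\sigma]=[M/\lambda M:\sigma],
\]
and this proves the first formula.

In the stable range, take $\sigma=\eta(\pi)$. By Theorem \ref{D}, the right side of the formula is $[r_\ell\,\Pi:\pi]$. The composition factors of $\Theta(\Pi)$ other than $\eta(\Pi)$ have rank less than $d$. So do their reductions, because twisted coinvariants are exact and commute with change of coefficients. They therefore contribute nothing to the left side, which equals $[r_\ell\,\eta(\Pi):\eta(\pi)]$.
\end{proof}

\end{document}
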